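\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cc}{{\cal C}}
\newcommand{\A}{{\cal A}}
\newcommand{\D}{{\cal D}}
\newcommand{\E}{{\cal E}}
\newcommand{\F}{{\cal F}}
\newcommand{\J}{{\cal J}}
\newcommand{\X}{{\cal X}}
\newcommand{\RR}{{\cal R}}
\newcommand{\HH}{{\mathbf H}}
\newcommand{\G}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\ori}{\operatorname{or}}
\newcommand{\ab}{\hspace*{8mm}}
\newcommand{\sect}[1]{\vskip 7mm\pagebreak[3]{\bf #1}\par\nopagebreak}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\setlength{\parindent}{0pt}
\setlength{\parskip}{4pt plus 3pt}

\centerline{\large\bf RESIDUES AND IRREDUCIBLE REPRESENTATIONS}
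\centerline{\large\bf OF HECKE ALGEBRAS}
\vskip 1cm

\ab\parbox[t]{110mm}{\small We show that the irreducible representations of a Hecke algebra are counted by the poles of Harish-Chandra's function $\mu$. The number of simple modules with a given central character is expressed, in closed form, through the M\"obius function of the poset of cosets along which $\mu$ has a pole. The formula is uniform in the root system and in the unequal parameters. It applies to the degenerate, affine and elliptic algebras of Ginzburg, Kapranov and Vasserot [GKV], and to their double affine versions. For any reductive $p$-adic group it gives the number of irreducible subquotients, and of square-integrable ones, of any representation induced from a supercuspidal one. When $\mu$ decays at infinity, it also counts the finite-dimensional simple modules of the Cherednik algebra.}
\vskip .7cm

\ab Two extreme cases are classical. The constituents of a regular principal series correspond to the chambers cut out by the poles of $\mu$ [Ro], and those of a unitary one are governed by the $R$-group [Si]. In between, $\mu$ is known to decide whether a discrete series constituent exists [HO], [Op], [He]. To find how many constituents there are, one has used geometric parametrizations [KL], [V], [VV], the classification of discrete series [OS], [CO], or Lusztig's algorithm [L2]. We do not know of an earlier closed formula.

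\ab Our starting point is the description of the Hecke algebra by residues [GKV]. Localized at a weight, it turns characters of modules into functions on the chambers of a hyperplane arrangement. We prove that the leading terms of these functions are logarithmic forms which obey residue conditions of their own. Chamber models of Hecke algebras appear in [KhL], [We], [Li]. The bilinear form on chambers used below is Varchenko's [Va]; it occurs in this subject in [L2], [LY], and its classical limit is the form of [SV]. The positivity argument of \S5 follows the pattern of [Kac, 11.7].

\sect{1. Main formula.}

{\bf 1.1.}\enspace Fix a root datum of finite or affine type, with lattice $X$, Weyl group $W$ and set of real roots $R$. The simple roots are linearly independent. The coroots need not be, so that Cherednik's algebra is included. Let $\cc$ be a connected 1-dimensional complex algebraic group, written multiplicatively, and let $T=\cc\otimes X^\vee$. Fix $W$-invariant parameters $q_\al\in\cc\setminus\{1\}$; in [GKV] they are denoted $q^{-2}$. The Hecke algebra $\HH$ consists of the finite sums $\sum f_w[w]\in\C(T)[W]$ such that:

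(1.1.1) the only singularities of $f_w$ are simple poles along divisors $t^\al=1$, and $f_w+f_{s_\al w}$ is regular along $t^\al=1$;

(1.1.2) $f_w$ vanishes along $t^\al=q_\al$ whenever $\al>0>w^{-1}\al$.

For elliptic $\cc$ these conditions are imposed locally on $T$. We need only the divisor of $\mu$, which is $\sum_{\al\in R}\bigl(\{t^\al=1\}-\{t^\al=q_\al\}\bigr)$.

\ab Fix $x\in T$. A {\it module over $Wx$} is an $\HH$-module which is a direct sum of finite-dimensional generalized weight spaces, with weights in $Wx$. In finite type the simple ones are the simple modules with central character $Wx$. In affine type we always assume that $x^\delta$ has infinite order, $\delta$ being the null root, and that the $q_\al$ generate a torsion-free group.

{\bf Definition 1.2.} A {\it linear datum} consists of a real vector space $V$, a finite group $\G$ acting on it, not necessarily faithfully, and two finite $\G$-stable sets $\Phi_0,\Phi_1\subset V^*\setminus 0$. Here $\Phi_0$ is a reduced root system whose Weyl group $W_0$ is given as a normal subgroup of $\G$. No element of $\Phi_1$ is a multiple of a root in $\Phi_0$, or a positive multiple of another element of $\Phi_1$. An {\it affine datum} has in addition an invariant linear form $h\ne0$.

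\ab Put $E=Z=V$ in the linear case, and $E=\{h=1\}$, $Z=\{h=0\}$ in the affine case. The {\it hyperplanes} $H$ of the datum are indexed by $\Phi_1\sqcup(\Phi_0/\pm1)$. Those of the first kind have weight $k_H=1$. The others, called {\it mirrors}, have weight $k_H=-2$. For $L\subset V$ and $z\in Z$ set
$$k(L)=\sum_{H\supset L}k_H,\qquad \kappa(z)=\sum_{H\not\ni z}k_H .$$

\ab The {\it datum of $x$} has for $V$ the quotient of $X^\vee\otimes\R$ by the common kernel of the roots, and
$$\G=W_x,\qquad \Phi_0=\{\al: x^\al=1\},\qquad \Phi_1=\{\al: x^\al=q_\al\}.$$
In affine type we take $h=\delta$. Thus $k(L)$ is the order of the pole of $\mu$ along $L$, and $\kappa(z)$ is the order of decay, in the direction $z$, of the leading term of $\mu$ at $x$.

{\bf 1.3.}\enspace Call $g\in\G$ {\it regular} if its fixed space $E^g$ lies in no hyperplane. A {\it flat} is a pair $(g,L)$, where $g$ is regular and $L$ is a non-empty intersection of $E^g$ with some of the hyperplanes. We write $E^g/L$ for the normal space. Let ${\cal P}_g$ be the set consisting of $E^g$ and of the flats $L\subset E^g$ with $k(L)>0$.

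\ab If $\ga$ commutes with $g$, let $m(g,\ga,L)$ be the M\"obius function of the poset of $\ga$-stable elements of ${\cal P}_g$. That is, $m(g,\ga,E^g)=1$, and for $L\ne E^g$ the sum of $m(g,\ga,L')$ over the $\ga$-stable $L'\supset L$ in ${\cal P}_g$ is zero. Put
$$N_p=\frac1{|\G|}\sum_{g,\ga,L}\det(-\ga\,|\,E^g/L)\;m(g,\ga,L).\eqno(1.3.1)$$
Here $g$ is regular, $\ga$ commutes with $g$, and $L\in{\cal P}_g$ is $\ga$-stable of dimension $p$. In finite type we need the following condition:

$(*)$ if $L$ is the fixed space of a subgroup of $\G$ and some $\la\in\Phi_1$ vanishes on $L$, then $k(L)\ne0$.

\vskip 2mm
{\bf Theorem 1.4.} {\it Let the root datum be of affine type, or of finite type with $(*)$ satisfied. Then the number of simple modules over $Wx$ equals $\sum_pN_p$.}
\vskip 2mm

{\bf (1.5) Remarks.} (a) If $\G=W_0$, only $g=1$ is regular. If $\G=1$, the sum is Zaslavsky's formula [Za] for the number of chambers, in agreement with [Ro]. At the subregular point of $G_2$ we have $\G=\{1,s\}$, one mirror and four other lines. The terms $\ga=1$ contribute $(1,4,3)$ to $2(N_2,N_1,N_0)$, and the terms $\ga=s$ contribute $(1,0,1)$. This gives five simple modules, and $N_0=2$ counts the discrete series among them.

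(b) Condition $(*)$ is vacuous if the $q_\al$ generate a torsion-free group: the point $y$ of Lemma 2.6 then lies in $L$, and $\la(y)\ne0$. This covers $\cc=\C^+$ and all positive parameters.

(c) Condition $(*)$ also holds at roots of unity if $\cc=\C^\times$, $R$ is irreducible, $\G=W_0$ and all $q_\al\ne\pm1$. Indeed, $x$ is then isolated in the Levi subsystem of roots vanishing on $L$. Some root of this subsystem takes a value other than $\pm1$, so its type is $E_6$, $E_6A_1$, $E_7$, $E_8$, $F_4$ or $G_2$. From the vertices of the extended diagrams with marks $\ge3$ one reads off the numbers of elements of $\Phi_0$ and $\Phi_1$ vanishing on $L$. They are $(18,27)$, $(20,27)$; $(36,45)$, $(26,32)$; $(72,84)$, $(78,81)$, $(58,56)$, $(52,64)$, $(40,50)$, $(38,36)$, $(38,45)$; $(12,18)$, $(12,9)$, $(14,8)$; $(6,3)$. No pair has equal entries.

(d) If $(*)$ fails, we prove only that $\sum N_p$ is the dimension of the span of the characters defined in 3.1.
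\vskip 2mm

\ab Theorem 1.4 occupies \S\S2--5. The last two sections contain the proofs of its companions below. Let $G$ be a connected reductive group over a non-archimedean local field, $P$ a parabolic subgroup with Levi factor $M$, and $\sigma$ an irreducible supercuspidal complex representation of $M$. Let $V={\mathfrak a}_M^*/{\mathfrak a}_G^*$, and let $\G$ be the stabilizer of $\sigma$ in $N_G(M)/M$. The zeros and poles of $\nu\mapsto\mu(\sigma\otimes\chi_\nu)$ through $\nu=0$ define a linear datum. Solleveld [So] provides a 2-cocycle $\natural$ on $\G/W_0$, see 6.1. Let $N_p^\natural$ be the sum (1.3.1) with the factor $\natural(g,\ga)/\natural(\ga,g)$ inserted.

\vskip 2mm
{\bf Theorem 1.6.} {\it The normalized induced representation ${\rm Ind}_P^G\sigma$ has exactly $\sum_pN_p^\natural$ inequivalent irreducible subquotients. If $k(0)=\dim V$, exactly $N_0^\natural$ of them are essentially square-integrable.}
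\vskip 2mm

By [He], none of them is essentially square-integrable if $k(0)\ne\dim V$.

\vskip 2mm
{\bf Theorem 1.7.} {\it Let the root datum be of affine type, and assume $\kappa(z)>0$ for all $z\in Z\setminus0$. Then the number of finite-dimensional simple modules over $Wx$ is
$$\frac1{|\G|}\sum_{g,\ga,L}\det(-\ga\,|\,Z^g)\;m(g,\ga,L),\eqno(1.7.1)$$
summed as in (1.3.1), over flats of all dimensions.}
\vskip 2mm

For $\G=1$ this is the number of bounded chambers. We have no formula for the finite-dimensional modules without the assumption on $\kappa$.

\sect{2. Local algebras.}

{\bf 2.1.}\enspace Fix a datum. Its {\it chambers} are the components of the complement of the hyperplanes in $E$. For chambers $C,D$, let $\A(C,D)$ be the space of sums $\sum f_\ga[\ga]\in\C(V)[\G]$ such that:

(2.1.1) the only singularities of $f_\ga$ are simple poles along mirrors, and $f_\ga+f_{s_\al\ga}$ is regular along $\al=0$, for $\al\in\Phi_0$;

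(2.1.2) $f_\ga$ vanishes along $\la=0$ if $\la\in\Phi_1$ is positive on $D$ and negative on $\ga C$.

The proof of [GKV, Theorem 1.4] shows that these are the morphism spaces of a category $\A$. Let $n(C)$ be the number of $\la\in\Phi_1$ positive on $C$. We grade $\A(C,D)$ by $\deg f[\ga]=2\deg f+n(C)-n(D)$. Put
$$\theta(C,D)=\prod\la\Big/\prod\al,$$
where $\la\in\Phi_1$ and $\al\in\Phi_0$ run over the forms positive on $D$ and negative on $C$. The degree of $\theta(C,D)[1]$ is $d(C,D)$, the sum of $k_H$ over the hyperplanes separating $C$ from $D$.

\ab To a step between adjacent chambers attach the morphism $\la$ or $\al^{-1}(1-[s_\al])$, according to the kind of wall. In the first case $\la$ is the equation of the wall in $\Phi_1$ which is positive on the target; if there is none, take $1$. Let $\psi(C,D)$ be the product of these morphisms along a chosen minimal gallery from $C$ to $D$.

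{\bf Lemma 2.2.} {\it Let $\ell(\ga)$ be the number of mirrors separating $\ga C$ from $D$, and filter $\A(C,D)$ by the largest $\ell(\ga)$ with $f_\ga\ne0$. The associated graded space is $\bigoplus_\ga\C[V]\,\theta(\ga C,D)[\ga]$. The elements $\psi(\ga C,D)[\ga]$ form a basis of $\A(C,D)$ over $\C[V]$, on either side.}

{\sc Proof:} We argue as in [GKV, 2.8]. If the mirror of $\al$ does not separate $\ga C$ from $D$, then $\ell(s_\al\ga)>\ell(\ga)$. So a leading coefficient $f_\ga$ has no pole there, and it lies in $\C[V]\theta(\ga C,D)$. Conversely, $\psi(\ga C,D)[\ga]$ has leading term $\theta(\ga C,D)[\ga]$, since its other terms come from proper subwords of a reduced word in $W_0$. $\quad\square$

{\bf Proposition 2.3.} {\it Form the datum of $x$ with $V=X^\vee\otimes\R$. Modules over $Wx$ are equivalent to finite-dimensional $\A$-modules on which $V^*$ acts nilpotently.}

{\sc Proof:} Conditions (1.1.1--2) commute with flat base change. Hence the completion of $\HH$ at $ux$, $u\in W$, is defined by the same conditions along the divisors through $ux$. They couple $f_w$ with $f_{s_\al w}$ only if $s_\al$ fixes $ux$. So the completion is a direct sum of pieces indexed by the points $u'x=w^{-1}ux$. A module over $Wx$ amounts to its generalized weight spaces together with the action of these pieces between them. (For elliptic $\cc$ this may be taken as the definition.)

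\ab The exponential map identifies the formal neighbourhood of $x$ with that of $0\in V_\C$, equivariantly for $\G$. It turns our divisors into hyperplanes. Let $C_0$ be the dominant Weyl chamber, and let $C\supset u'^{-1}C_0\cap E$ and $D\supset u^{-1}C_0\cap E$ be chambers of the datum. Then $a\mapsto[u]^{-1}a[u']$ carries (1.1.1--2) to (2.1.1--2), and identifies the piece above with the completion of $\A(C,D)$. Every chamber arises in this way. $\quad\square$

{\bf 2.4.}\enspace Add auxiliary linear hyperplanes of weight 0, including $Z$ in the affine case. We do this so that the enlarged arrangement is $\G$-stable, and so that $0$ and each $V^g$ are intersections of its hyperplanes. Its faces will be called {\it cells}; in the affine case we keep only those in $\{h\ge0\}$. The stabilizer $\G_F$ of a cell $F$ fixes a point of $F$, hence all of $F$. We may take the open cells as the objects of $\A$, crossing auxiliary walls by the morphism $1$.

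\ab Let $\A_F\subset\A$ consist of the open cells adjacent to $F$ and the morphisms supported on $\G_F$. It is the category of the datum {\it at $F$}, formed by $\G_F$ and the forms vanishing on $F$. This datum is affine if the original one is affine and $F\subset Z$, and is linear otherwise. It descends to $V/{\rm span}\,F$, where we call it the {\it transversal} datum. Dividing $V$ by a fixed subspace on which all the forms vanish removes a polynomial tensor factor from the category. It therefore does not change the simple modules in 2.3.

{\bf 2.5.}\enspace A linear datum is {\it of finite type} if $\Phi_0,\Phi_1$ come, as in 1.2, from a finite root system $R\subset V^*$, a homomorphism $x$ from ${\mathbb Z}R$ to any abelian group, and invariant parameters $q_\al\ne1$. Here $\G$ may be any group between $W_0$ and $W(R)$ fixing $x$.

\ab A linear datum is {\it of graded type} if there are a finite reduced root system $R'\subset V^*$, a finite group $W'=W(R')\rtimes\Omega$ acting on $V$, with $\Omega$ preserving a positive system, non-zero real $W'$-invariant parameters $c_\al$, and a point $y\in V$, such that
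$$\G=W'_y,\qquad\Phi_0=\{\al\in R':\al(y)=0\},\qquad\Phi_1=\{\al\in R':\al(y)=c_\al\}.$$
Both classes are closed under taking transversal data: keep the roots vanishing on $F$ and the group elements fixing $F$ pointwise.

\ab An affine datum is {\it of graded type} if its linear data at all points of $E$ are. Its affine data at points $z\in Z$ are then of graded type as well, as one sees by replacing $y\in E$ with $y+Nz$, $N\gg0$.

{\bf Lemma 2.6.} {\it A datum of finite type whose parameters generate a torsion-free group $\Lambda$ is of graded type. For an affine root datum, the datum of $x$ is of graded type.}

{\sc Proof:} Choose an embedding $\phi:\Lambda\to\R$. Put $R'=\{\al:x^\al\in\Lambda\}$, $W'=W(R')\G$ and $c_\al=\phi(q_\al)$. Let $y$ be the point in the span of the coroots of $R'$ with $\al(y)=\phi(x^\al)$. It is fixed by $\G$, and $W(R')_y=W_0$, so $W'_y=\G$. For an affine root datum, the stabilizer in $W$ of a point of $E$ is a finite Weyl group, and the first claim applies to it. $\quad\square$

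\sect{3. Characters.}

{\bf 3.1.}\enspace Let $K$ be the complexified Grothendieck group of finite-dimensional graded $\A$-modules, and $K_F$ that of $\A_F$. The invariant polynomials of positive degree are central, and the quotient by them is a finite-dimensional graded algebra. So $K$ is free over $\C[v^{\pm1}]$, with a basis indexed by the simple modules we want to count.

\ab Let $\F$ be the space of functions on the pairs $(g,C)$, where $C$ is a chamber and $gC=C$. By convexity, these pairs correspond to the chambers cut out on the spaces $E^g$, $g$ regular. Put
$$\ch_vM\,(g,C)=\sum_iv^i\,{\rm tr}\bigl([g],M(C)_i\bigr).$$
The {\it character} of $M$ is the value at $v=1$. Let $\X\subset\F^\G$ be the span of all characters. The character of $M|_{\A_F}$ is obtained by restricting that of $M$ to $\G_F$ and to the chambers adjacent to $F$.

{\bf 3.2.}\enspace We shall use a version of the duality complex of [Kat], [Au]. For a cell $F$ and an open cell $C$, let $F\circ C$ be the open cell containing $z+\ep c$, where $z\in F$, $c\in C$ and $\ep>0$ is small. Any open cell $D$ adjacent to $F$ is joined to $C$ by a minimal gallery through $F\circ C$. Hence Lemma 2.2 gives, compatibly with the filtrations,
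$$\A(D,C)=\bigoplus_{\ga\in\G/\G_F}\psi(\ga F\circ C,C)\,[\ga]\,\A_F(D,F\circ\ga^{-1}C).\eqno(3.2.1)$$
In particular the functor $i_F=\A\otimes_{\A_F}(-)$ is exact.

\ab Let $Q$ be either $Z$ or, in the affine case, $\{h\ge0\}$. Write $\ori(F)$ for the orientation line. The natural maps $i_{F'}M\to i_FM$, for $F\subset\overline{F'}$, define a complex
$$\D_jM=\Bigl(\bigoplus_{F\subset Q,\ \dim F=j}i_FM\otimes\ori(F)\Bigr)_\G,\qquad \D_0M=M.$$
By (3.2.1), $\D M(C)$ is the direct sum, over all cells $F\subset Q$, of the spaces $\psi(F\circ C,C)\otimes M(F\circ C)\otimes\ori(F)$.

\ab Order these summands by the number of mirrors separating $F\circ C$ from $C$, and then by the number of all hyperplanes of 2.4 doing so. If $F\subset\overline{F'}$, then $\psi(F'\circ C,C)$ equals $\psi(F\circ C,C)\psi(F'\circ C,F\circ C)$ up to terms with smaller $\ell$. So the differential respects the order. The associated graded complex is the sum, over open cells $D$, of $M(D)$ tensored with the Borel--Moore chain complex of $Q\cap\Sigma_D$, where
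$$\Sigma_D=\{z:\ z+\ep c\in D\ \mbox{ for small }\ep>0\}.$$
If $D\ne-C$, a line parallel to $c$ meets $\Sigma_D$ in a half-open interval or not at all. Hence $\Sigma_D$ is acyclic. If $D=-C$, then $\Sigma_D=D$.

\ab Let $C_\infty$ be the cell with closure $\overline C\cap Z$. Let $j(M)$ be the largest $\dim C_\infty$ with $M(C)\ne0$.

{\bf Lemma 3.3.} (i) {\it For an affine datum, each $\xi\in K$ equals $\sum\pm i_F(\xi|_{\A_F})$, summed over the non-zero cells modulo $\G$.}

(ii) {\it Suppose $\kappa$ has the same non-zero sign on all the cells $C_\infty\ne0$. Then $\xi\in K$ restricts to zero at all non-zero cells $F\subset Z$ if and only if it is a combination of simple modules with $j(M)=0$.}

{\sc Proof:} (i) Take $Q=\{h\ge0\}$. Then $\Sigma_D\subset Q$ and $D\ne-C$, so $\D M$ is exact.

\ab (ii) The `if' part is clear. Take $Q=Z$, and suppose $j(M)\le j$, where $j>0$. If $\dim C_\infty>j$, then $\D M(C)=0$. If $\dim C_\infty=j$, then $M(F\circ C)=0$ unless $F$ lies in $Y={\rm span}\,C_\infty$. Apply the computation above inside $Y$, with $c\in C_\infty$. It shows that $\D M(C)$ has homology only in degree $j$. This homology is $M((-C_\infty)\circ C)$, with degrees raised by $\kappa(c)$.

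\ab Consider the span of the simple modules with $j(M)\le j$, modulo those with $j(M)<j$. The Euler characteristic of $\D$ defines an operator on it. Up to sign, its $n$-th power sends a module to a module whose composition factors carry shifts tending to $\pm\infty$ with $n$. So the operator has no non-zero fixed vector. But it fixes any $\xi$ whose restrictions vanish. $\quad\square$

{\bf Proposition 3.4.} {\it Suppose the characters of simple modules are linearly independent for the transversal data at all cells $F\ne0$. Then they are so for the datum itself, provided that it is affine, or $V^\G\ne0$, or $\Phi_1=\emptyset$. In particular, they are linearly independent for every datum of graded type.}

For weight multiplicities, results of this kind are proved in [EM], [BC], [Ma].

{\sc Proof:} Set $v=1$, and let $\xi$ have zero character. Its restrictions to all $\A_F$, $F\ne0$, vanish. In the affine case $\xi=0$ by 3.3(i).

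\ab Let the datum be linear. If $V^\G\ne0$, choose an invariant form $h\ne0$. By 3.3(i), $\xi$ vanishes on the full subcategories formed by the cells in $\{h>0\}$ and in $\{h<0\}$. The non-zero restrictions of distinct simple modules to a full subcategory are distinct and simple. So $\xi=0$.

\ab If $\Phi_1=\emptyset$, then all chambers are conjugate and $\A(C,C)={\rm End}_{\C[V]^{W_0}}\C[V]\rtimes\G_C$, cf.\ [GKV, 2.3]. The simple modules are the tensor products of the coinvariant algebra with the irreducible representations $\rho$ of $\G_C$. Their characters $|W_0^g|\,{\rm tr}\rho(g)$ are independent.

\ab Finally, in a linear datum of graded type $y$ is invariant, and $y\neq 0$ if $\Phi_1\ne\emptyset$. The last claim follows by induction on $\dim V$. $\quad\square$

\sect{4. Filtration by flats.}

{\bf 4.1.}\enspace Choose an equation $\xi_H$ of each hyperplane of the datum, and let $x_H=\pm1$ be its sign. For a set $I$ of hyperplanes put $x_I=\prod x_H$ and $k_I=\prod k_H$. For each regular $g$ we view $x_I$ as a function on the chambers of $E^g$. Let $\F^p\subset\F$ be spanned by those with $|I|\le\dim E^g-p$. The theorem of Varchenko and Gelfand [VG] says that
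$$\gr^p\F=\F^p/\F^{p+1}=\bigoplus_{\dim L=p}\F_L,\qquad \F_L\simeq OS_L\otimes\ori(E^g/L).\eqno(4.1.1)$$
The sum is over flats $(g,L)$. The space $\F_L$ is spanned by the classes of the $x_I$ such that $I$ cuts out $L$ transversally in $E^g$; non-transversal monomials of that degree have class zero. The Orlik--Solomon space $OS_L$ is spanned by the corresponding forms $\bigwedge d\log\xi_H$. The isomorphism sends $x_I$ to this form tensored with the orientation $\bigwedge d\xi_H$.

\ab Put $(u,f)=|\G|^{-1}\sum\bar uf$, and let $U^p$ be the orthogonal complement of $\F^{p+1}$. For $u\in U^p$ set
$$S_pu=\sum_g\ \sum_{|I|=\dim E^g-p}k_I\,(x_I,u)\,x_I\ \in\ \gr^p\F.$$
The image of $S_p$ is a sum $\J^p=\bigoplus\J_L$, where $\J_L\subset\F_L$ depends only on the hyperplanes through $L$. It carries the non-degenerate Hermitian form $\langle S_pu,S_pu'\rangle=(u,S_pu')$. This form is indefinite in general, since mirrors have negative weight.

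\ab Let $\G_{g,L}$ be the group of elements commuting with $g$ and fixing $L$ pointwise. Let $\E_L\subset\J_L$ be its space of invariants.

\vskip 2mm
{\bf Theorem 4.2.} {\it For a datum of graded or of finite type, $\gr^p\X=(\J^p)^\G$ for all $p$, and the form is positive definite on each $\E_L$.}
\vskip 2mm

\ab Restriction of functions to a cell $F$ replaces $x_H$ by a constant if $H\not\supset F$. Take $F$ open in the span of a flat $L$. The transversal datum is linear, and $\F_L$ is a summand of its $\gr^0$. We obtain:

(4.2.1) if the theorem holds with $p=0$ for the transversal datum at $L$, then the $L$-components of $\gr\X$ lie in $\J_L$, and the form on $\E_L$ is positive definite.

{\bf 4.3.}\enspace For a representation $\rho$ of $\G_C$, consider the projective module $\A(C,-)\otimes_{\G_C}\rho$. Attach to it the invariant function $u$ supported on the orbit of $C$, with $u(g,C)={\rm tr}\rho(g)$. By linearity, each $u\in\F^\G$ defines a virtual projective $P_u$. The pairing $\dim{\rm Hom}(P_u,M)$ equals $(u,\ch_1M)$.

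\ab Compute traces on the graded space of Lemma 2.2, noting that $\theta(C,D)$ is fixed by $\G_C\cap\G_D$. We find $\ch_vP_u=Bu$, where
$$Bu\,(g,D)=\frac1{\det(1-v^2g\,|\,Z)}\sum_{gC=C}v^{d(C,D)}u(g,C).$$
In the affine case there is an extra factor $(1-v^2)^{-1}$, which will not matter. Now
$$v^{d(C,D)}=\prod_H\Bigl(\frac{1+v^{k_H}}2+\frac{1-v^{k_H}}2\,x_H(C)\,x_H(D)\Bigr).$$
Put $v=e^{-\ep}$ and expand the product. The term with $x_I$ has order $\ep^{|I|}$, and the determinant has order $\ep^{\dim E^g}$. Therefore:

(4.3.1) for $u\in U^p$, the series $\ep^pBu$ is regular at $\ep=0$; its value lies in $\F^p$ and has class $S_pu$.

Here we suppress positive factors depending on $p$ and on the conjugacy class of $g$. They affect neither images nor signs.

\ab Let $\tilde\X\supset\X$ be the space of values at $\ep=0$ of the regular elements in the $\C((\ep))$-span of the graded characters. If the characters of simple modules are independent, then $\tilde\X=\X$. A finitely generated projective is free over a central polynomial subalgebra, so $Bu$ lies in this span. Hence
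$$(\J^p)^\G\subset\gr^p\tilde\X.\eqno(4.3.2)$$

{\bf 4.4.} {\sc Proof of Theorem 4.2 in graded type:} By 3.4, $\tilde\X=\X$. In view of (4.2.1) and (4.3.2), it is enough to treat a linear datum. By induction on $\dim V$ we may assume the theorem for $p>0$.

\ab Let ${\mathbb H}$ be the algebra 1.1 for $R'$, $\cc=\C^+$ and the parameters $c_\al$, crossed with $\Omega$. This is the graded Hecke algebra [L1]. Proposition 2.3, with the same proof, identifies its modules over $W'y$ with $\A$-modules. This preserves ${\rm Ext}$, since both algebras are finite over noetherian centres. Every ${\mathbb H}$-module $M$ has a Koszul resolution with terms ${\mathbb H}\otimes_{W'}(\Lambda^iV^*\otimes M)$, see [Ch]. So the simple $\A$-modules have finite projective dimension, and the Euler form
$$EP(M,M')=\sum_i(-1)^i\dim{\rm Ext}^i(M,M')=\frac1{|W'|}\sum_{w\in W'}\det(1-w)\,\overline{{\rm tr}_M(w)}\,{\rm tr}_{M'}(w)$$
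is positive semidefinite.

\ab Choose subspaces $U_p\subset(U^p)^\G$ which pair perfectly with $\gr^p\X$. For $p>0$ we have $\gr^p\X=(\J^p)^\G$, so $S_p$ is injective on $U_p$. The sum of the $U_p$ pairs perfectly with $\X$. By 3.4 and Nakayama's lemma, the corresponding $P_u$ span the Grothendieck group of projectives over $\C[[\ep]]$. Thus for any $\xi\in K$, projective resolutions give
$$\xi=P_u,\qquad \ch_v\xi=\sum_pBu_p,\qquad u=\sum_p u_p,\quad u_p\in U_p[[\ep]].$$

\ab We claim that $\ep^p$ divides $u_p$. If not, let $n>0$ be the largest order of pole among the $\ep^{-p}u_p$. Let $u'_p$ be the value of $\ep^{n-p}u_p$ at $0$, and let $p$ be the least index with $u'_p\ne0$. Then $p>0$. Multiply the formula for $\ch_v\xi$ by $\ep^n$ and set $\ep=0$. By (4.3.1) we get $S_pu'_p=0$, a contradiction.

\ab It follows that $u(0)=u_0(0)$, and that the class of $\ch_1\xi$ in $\gr^0\F$ is $a=S_0u_0(0)$. So $\gr^0\X=(\J^0)^\G$, and
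$$EP(\xi,\xi)=(u_0(0),a)=\langle a,a\rangle.\eqno(4.4.1)$$
The form on $(\J^0)^\G$ is thus semidefinite and non-degenerate, hence positive definite. $\quad\square$

{\bf 4.5.} {\sc Proof of Theorem 4.2 in finite type:} Choose $W$-invariant real numbers $c_\al$ whose values on distinct orbits are linearly independent over ${\mathbb Q}$. On $V\oplus\R$, with last coordinate $h$, consider the affine datum formed by $\G$, $\Phi_0$ and the forms $\la-c_\la h$, $\la\in\Phi_1$. We mark its objects by $+$. Its datum at $y\in E^+$ is of finite type, with values $(x^\al,\al(y))$ and parameters $(q_\al,c_\al)$. By Lemma 2.6, the affine datum is of graded type, so 4.4 applies to it.

\ab Each chamber in $V$ is the asymptotic cone of a unique chamber in $E^+$. By Lemma 2.2, $\A$ is the full subcategory of $\A^+/(h)$ on these chambers. So the simple $\A$-modules are the non-zero restrictions of simple $\A^+$-modules. Hence $\X=r\X^+$, where $r:\F^+\to\F$ is restriction.

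\ab The map $r$ sends each $x_H$ to the sign of the parallel linear hyperplane. It respects the filtrations, and $S_p=rS_p^+r^*$. Since $S^+_p$ is positive semidefinite on invariants, so is $S_p$, and $(\J^p)^\G=r(\J^{+p})^\G$. Therefore $(\J^p)^\G\subset\gr^p\X$, with equality for $p=0$. Now apply (4.2.1). $\quad\square$

\sect{5. Residue complex.}

{\bf 5.1.}\enspace Fix a regular $g$, and put $\RR_L=\J_L\otimes\ori(L)\subset OS_L\otimes\ori(E^g)$. The space $OS=\bigoplus OS_L$ has two differentials [OT]. One is the sum of residues $\p$, which deletes one factor $d\log\xi_H$ at a time, with alternating signs. The other is multiplication by
$$\omega=\sum k_H\,d\log\xi_H,$$
that is, by $-d\log$ of the leading term of $\mu$. {\it Both preserve $\bigoplus\RR_L$, and they are adjoint to each other there}, cf.\ [SV].

\ab To see this, let $\Lambda$ be spanned by the exterior monomials $e_I$, where $I$ has non-empty intersection in $E^g$. Declare them orthogonal, with $\langle e_I,e_I\rangle=1/k_I$. The two operators lift to $\Lambda$, monomials with empty intersection being dropped, and the lifts are adjoint. They preserve the kernel of the projection $\pi:\Lambda\to OS$, hence also $(\ker\pi)^\perp$. But $S=\pi\pi^*$. So $\bigoplus\RR_L$ is the image of $(\ker\pi)^\perp$, with the induced form.

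\ab If only the hyperplanes through a flat $L$ are retained, we have
$$\p\omega+\omega\p=k(L)\qquad\mbox{on}\quad\bigoplus_{L'\supset L}OS_{L'}.\eqno(5.1.1)$$

{\bf Proposition 5.2.} {\it Let the datum be of graded or finite type, and let $L\ne E^g$. If $k(L)\le0$, then $\E_L=0$. If $k(L)>0$, the complex $\bigl(\bigoplus_{L'\supset L}\RR_{L'},\p\bigr)$ is exact.}

{\sc Proof:} The second claim follows from (5.1.1). For the first, let $a\in\E_L\otimes\ori(L)$. It has top degree, so $k(L)\langle a,a\rangle=\langle\p a,\p a\rangle$. Since $\G_{g,L'}\subset\G_{g,L}$, the components of $\p a$ lie in the spaces $\E_{L'}\otimes\ori(L')$. By Theorem 4.2 the left side is $\le0$, and the right side is positive unless $\p a=0$. But $\p$ is injective in top degree, as $\p\,d\log\xi_H+d\log\xi_H\,\p=1$. So $a=0$. $\quad\square$

{\bf Corollary 5.3.} {\it We have $\dim\gr^p\X=N_p$. If $\RR_p$ denotes the sum of $\RR_L$ over all flats $(g,L)$ of dimension $p$, then $\sum(-1)^p\dim\RR_p^\G$ equals (1.7.1).}

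{\sc Proof:} For $L\in{\cal P}_g$, regard $\ga\mapsto m(g,\ga,L)$ as a virtual representation ${\sf m}_L$ of the stabilizer of $(g,L)$. We claim that, as virtual representations of this group,
$$(-1)^{\dim E^g/L}\,\E_L\otimes\ori(L)=\bigl({\sf m}_L\otimes\ori(E^g)\bigr)^{\G_{g,L}}.\eqno(5.3.1)$$
This is clear for $L=E^g$. For other $L$, the definition of $m$ says that $\bigoplus_{L'\supset L}{\sf m}_{L'}=0$. Tensor this with $\ori(E^g)$ and take $\G_{g,L}$-invariants. Take the same invariants in the exact complex of 5.2. In either sum, the term of $L'$ may first be replaced by its $\G_{g,L'}$-invariants. Then the flats outside ${\cal P}_g$ drop out, by 5.2, and the terms with $L'\ne L$ agree, by induction. This proves (5.3.1).

\ab Sum (5.3.1) over the flats and take $\G$-invariants. This gives the second claim. Doing the same after tensoring with $\ori(L)$ gives $\dim(\J^p)^\G=N_p$. $\quad\square$

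{\bf 5.4.}\enspace Residues can be computed by restriction. Let $f$ be a function on the chambers of $E^g$, with class $a\in\gr^0\F$. For a one-dimensional cell $F\subset Z^g$, let $a_F$ be the class in $\gr^1\F$ of the restriction of $f$ to $F$, and let $[F]$ be the outward orientation. Then
$$\sum_Fa_F\otimes[F]=\pm2\,\p a,\eqno(5.4.1)$$
with a sign independent of $f$. Indeed, we may take $f=x_I$ with $I$ transversal. If $|I|=\dim E^g$, each $H\in I$ contributes the two rays along which $I\setminus\{H\}$ intersects. They give opposite values of $x_H$ and opposite orientations, so their terms add up. If $|I|=\dim E^g-1$, the two rays along $I$ cancel. All other terms are zero.

{\bf 5.5.} {\sc Proof of Theorem 1.4:} By 5.3, $\dim\X=\sum N_p$. It remains to show that the characters of simple modules are independent. In affine type this follows from 2.6 and 3.4.

\ab In finite type use induction on $\dim V$; condition $(*)$ passes to transversal data. By 3.4 we may assume $V^\G=0$ and $\Phi_1\ne\emptyset$. Then $k(0)\ne0$, by $(*)$. Here $C_\infty=C$, and $\kappa=k(0)$ on open cells. So Lemma 3.3(ii) shows that the {\it graded} characters are independent. Thus $\dim\tilde\X$ is the number of simple modules, and it suffices to prove $\gr^p\tilde\X\subset\J^p$.

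\ab By induction, the restriction of $f\in\tilde\X$ to any non-zero cell is a combination of characters. As in (4.2.1), this settles the case $p>0$. By (5.4.1) it also shows that $\p a\in\RR_1$, where $a$ is the class of $f$ in $\gr^0\F$. Hence $a=\omega\p a/k(0)$ lies in $\J^0$. $\quad\square$

\sect{6. $p$-adic groups.}

{\bf 6.1.}\enspace Write $\sigma=\sigma_u\otimes\chi_y$, with $\sigma_u$ unitary and $y\in{\mathfrak a}_M^*$. The rank one factors of $\mu$ vanishing at $\sigma_u$ define a root system $R'$. The stabilizer of $\sigma_u$ has the form $W(R')\rtimes\Omega$. On real twists of $\sigma_u$, the factor of $\al\in R'$ has a double zero at $\al=0$ and simple poles at $\al=\pm c_\al$, where $c_\al>0$. There are no other zeros or poles.

\ab We use [So, Theorem B]. It gives an equivalence between the finite length representations whose cuspidal supports are real twists of $\sigma_u$, and the finite-dimensional modules with real weights over the graded Hecke algebra of $(R',c)$ crossed with a twisted group algebra $\C[\Omega,\natural]$. Cuspidal supports correspond to orbits of weights.

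\ab Choose a finite central extension $\tilde\Omega$ of $\Omega$, with kernel $A$, such that $\C[\Omega,\natural]$ is the summand of $\C[\tilde\Omega]$ given by a character $\zeta$ of $A$. We obtain a datum of graded type, with group $\tilde\G$. The subquotients of ${\rm Ind}_P^G\sigma$ correspond to those of its simple modules on which $A$ acts by $\zeta$.

{\bf 6.2.} {\sc Proof of Theorem 1.6:} The characters of these modules span the $\zeta$-eigenspace in $\X$ for the action of $A$ by translation of $g$. All constructions of \S\S4--5, including (5.3.1), are equivariant for $\tilde\G\times A$. An element $(\tilde\ga,a)$ preserves the summand of $\tilde g$ exactly when $a$ cancels the commutator of $\tilde\ga$ and $\tilde g$. The value of $\zeta$ on this commutator is $\natural(\ga,g)/\natural(g,\ga)$. So the eigenspace in $\gr^p\X$ has dimension $N_p^\natural$. (Inverting $\natural$ does not change the sum: replace $\ga$ by $\ga^{-1}$.) With 3.4 this proves the first claim.

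\ab Now let $k(0)=\dim V$. After a twist, the central character is unitary. We compute ${\rm Ext}$ with this character fixed, which corresponds to dividing by ${\mathfrak a}_G^*$ as in 2.4. By (4.4.1), $N_0^\natural$ is the rank of $EP$ on the span of the subquotients. The form $EP$ vanishes on properly induced representations [SS, III.4]. The square-integrable representations are orthonormal for it [Me]. By the Langlands classification, it remains to see that every tempered subquotient is square-integrable.

\ab Otherwise, up to conjugacy, $\sigma$ is the cuspidal support of a square-integrable representation $\tau$ of a proper Levi subgroup $M'\supset M$. Put $L={\mathfrak a}_{M'}^*/{\mathfrak a}_G^*$. By [He], $k(L)={\rm codim}\,L$. The factors of $\mu$ not belonging to $M'$, restricted to $L$, make up the $\mu$-function of $\tau$ up to a constant. That function is regular at unitary points [Wa, IV.3, V.2]. Hence $k(0)\le k(L)<\dim V$, a contradiction. $\quad\square$

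\sect{7. Cherednik algebra.}

\ab We keep the assumptions of Theorem 1.7. Write $\vec L\subset Z$ for the direction of a flat.

{\bf Lemma 7.1.} {\it The complex $(\RR_\bullet^\G,\p)$ has no cohomology in degrees $p>0$.}

{\sc Proof:} It suffices to show that $\Delta=\p\omega+\omega\p$ is invertible in these degrees. Fix $g$ and a direction $Y\ne0$, and let $a\in\bigoplus_{\vec L=Y}\RR_L$. Write $\omega=\omega'+\omega''$, where $\omega'$ collects the hyperplanes containing $Y$. Then $\omega'a=0$. Each of the other hyperplanes meets every flat of direction $Y$ transversally. Hence
$$\Delta a=\omega'\p a+\kappa(z)\,a,$$
for generic $z\in Y$. So $\Delta$ preserves the $(g,Y)$-component. Applying 5.1 to the hyperplanes containing $Y$, we get
$$\langle\Delta a,a\rangle=\langle\p a,\p a\rangle+\kappa(z)\langle a,a\rangle.$$
Let $a\ne0$ be a component of a $\G$-invariant vector. It is fixed by each $\G_{g,L'}$ with $\vec{L'}\supset Y$. So the right side is positive, by Theorem 4.2. $\quad\square$

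{\bf 7.2.} {\sc Proof of Theorem 1.7:} A chamber contains finitely many alcoves if and only if it is bounded. By 2.3, a simple module over $Wx$ is therefore finite-dimensional exactly when $j(M)=0$. Consider the complex of free $\C[v^{\pm1}]$-modules
$${\cal K}^j=\Bigl(\bigoplus_{F\subset Z,\ \dim F=j}K_F\otimes\ori(F)\Bigr)^\G,$$
whose differential is given by restriction. By Lemma 3.3(ii), the number we want is the rank of $H^0({\cal K})$.

\ab Set $v=1$. The data at the cells $F$ are of graded type. By 3.4 we may replace classes by their characters, and filter these as in 4.1. By Theorem 4.2, the associated graded complex is
$$\Bigl(\bigoplus_{(g,L)}\J_L\otimes C_c^\bullet(\vec L)\Bigr)^\G,$$
where $C^\bullet_c(\vec L)$ is the cellular complex computing cohomology with compact supports. That cohomology is $\ori(L)$, in degree $\dim L$. So the first page of the spectral sequence has the single term $\RR_p^\G$ in each degree $p$.

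\ab Apply (5.4.1) to the transversal data at the $p$-dimensional cells of $Z$. It shows that the differential on this page is a non-zero multiple of $\p$ in each degree. By Lemma 7.1, ${\cal K}|_{v=1}$ is exact in positive degrees. By semicontinuity, so is ${\cal K}\otimes\C(v)$. Hence the rank of $H^0({\cal K})$ is the Euler characteristic $\sum(-1)^p\dim\RR_p^\G$. By Corollary 5.3 it equals (1.7.1). $\quad\square$

\vskip 1cm
\centerline{\bf References}
{\small

[Au] A.-M. Aubert, Dualit\'e dans le groupe de Grothendieck de la cat\'egorie des repr\'esentations lisses de longueur finie d'un groupe r\'eductif $p$-adique, {\it Trans. AMS} {\bf 347} (1995).

[BC] D. Barbasch, D. Ciubotaru, Hermitian forms for affine Hecke algebras, arXiv:1312.3316.

[Ch] K.Y. Chan, Duality for Ext-groups and extensions of discrete series for graded Hecke algebras, {\it Adv. Math.} {\bf 294} (2016).

[CO] D. Ciubotaru, E. Opdam, A uniform classification of discrete series representations of affine Hecke algebras, arXiv:1510.07274.

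[EM] S. Evens, I. Mirkovi\'c, Fourier transform and the Iwahori--Matsumoto involution, {\it Duke Math. J.} {\bf 86} (1997).

[GKV] V. Ginzburg, M. Kapranov, E. Vasserot, Residue construction of Hecke algebras, {\it Adv. Math.} {\bf 128} (1997); alg-geom/9512017.

[He] V. Heiermann, D\'ecomposition spectrale et repr\'esentations sp\'eciales d'un groupe r\'eductif $p$-adique, {\it J. Inst. Math. Jussieu} {\bf 3} (2004).

[HO] G. Heckman, E. Opdam, Yang's system of particles and Hecke algebras, {\it Ann. Math.} {\bf 145} (1997).

[Kac] V. Kac, {\it Infinite dimensional Lie algebras}, 3rd ed., Cambridge, 1990.

[Kat] S.-I. Kato, Duality for representations of a Hecke algebra, {\it Proc. AMS} {\bf 119} (1993).

[KL] D. Kazhdan, G. Lusztig, Proof of the Deligne--Langlands conjecture for Hecke algebras, {\it Invent. Math.} {\bf 87} (1987).

[KhL] M. Khovanov, A. Lauda, A diagrammatic approach to categorification of quantum groups I, {\it Represent. Theory} {\bf 13} (2009).

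[Li] W. Liu, Knizhnik--Zamolodchikov functor for degenerate double affine Hecke algebras: algebraic theory, {\it Represent. Theory} {\bf 26} (2022).

[L1] G. Lusztig, Affine Hecke algebras and their graded version, {\it J. AMS} {\bf 2} (1989).

[L2] G. Lusztig, Graded Lie algebras and intersection cohomology, arXiv:math/0604535.

[LY] G. Lusztig, Z. Yun, ${\mathbb Z}/m$-graded Lie algebras and perverse sheaves II, {\it Represent. Theory} {\bf 21} (2017).

[Ma] M.J. Mackie, Weights and characters for affine Hecke algebras, arXiv:2607.10010.

[Me] R. Meyer, Homological algebra for Schwartz algebras of reductive $p$-adic groups, in {\it Noncommutative geometry and number theory}, Vieweg, 2006.

[Op] E. Opdam, On the spectral decomposition of affine Hecke algebras, {\it J. Inst. Math. Jussieu} {\bf 3} (2004).

[OS] E. Opdam, M. Solleveld, Discrete series characters for affine Hecke algebras and their formal degrees, {\it Acta Math.} {\bf 205} (2010).

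[OT] P. Orlik, H. Terao, {\it Arrangements of hyperplanes}, Springer, 1992.

[Ro] F. Rodier, D\'ecomposition de la s\'erie principale des groupes r\'eductifs $p$-adiques, {\it Lecture Notes in Math.} {\bf 880} (1981).

[Si] A. Silberger, The Knapp--Stein dimension theorem for $p$-adic groups, {\it Proc. AMS} {\bf 68} (1978).

[So] M. Solleveld, Endomorphism algebras and Hecke algebras for reductive $p$-adic groups, arXiv:2005.07899.

[SS] P. Schneider, U. Stuhler, Representation theory and sheaves on the Bruhat--Tits building, {\it Publ. Math. IHES} {\bf 85} (1997).

[SV] V. Schechtman, A. Varchenko, Arrangements of hyperplanes and Lie algebra homology, {\it Invent. Math.} {\bf 106} (1991).

[V] E. Vasserot, Induced and simple modules of double affine Hecke algebras, {\it Duke Math. J.} {\bf 126} (2005).

[Va] A. Varchenko, Bilinear form of real configuration of hyperplanes, {\it Adv. Math.} {\bf 97} (1993).

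[VG] A. Varchenko, I. Gelfand, Heaviside functions of a configuration of hyperplanes, {\it Funct. Anal. Appl.} {\bf 21} (1987).

[VV] M. Varagnolo, E. Vasserot, Finite-dimensional representations of DAHA and affine Springer fibers: the spherical case, {\it Duke Math. J.} {\bf 147} (2009).

[Wa] J.-L. Waldspurger, La formule de Plancherel pour les groupes $p$-adiques, d'apr\`es Harish-Chandra, {\it J. Inst. Math. Jussieu} {\bf 2} (2003).

[We] B. Webster, Gelfand--Tsetlin modules in the Coulomb context, arXiv:1904.05415.

[Za] T. Zaslavsky, Facing up to arrangements, {\it Mem. AMS} {\bf 154} (1975).

}
\end{document}
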